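\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand\theintrotheorem{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Cs}{\ensuremath{\mathrm{C}^\ast}}
\newcommand{\C}{\mathbb C}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\calO}{\mathcal O}
\newcommand{\calT}{\mathcal T}
\newcommand{\calH}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\spec}{sp}

\begin{document}

\title[Brouwer's theorem holds over every \Cs-algebra]
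{Brouwer's fixed point theorem holds over every \Cs-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L05, 46L09, 46L35, 47H10, 20F70}
\keywords{Fixed point theorem, free product, equations over groups,
real rank, Cuntz algebras}

\begin{abstract}
We prove that every system of equations $y_i=f_i(y)$, where the $f_i$ are
contractive noncommutative functions with coefficients in an arbitrary unital
\Cs-algebra $D$, has a solution in a \Cs-algebra containing $D$. No traces or
finite-dimensional approximations are assumed. It follows that unitary
equations of exponent sum one are solvable over every unital \Cs-algebra; for
groups, this is Kervaire's conjecture. We also obtain a form of Pagliero's
obstruction to uniqueness of embeddings for all unital \Cs-algebras, and
properly infinite \Cs-algebras of infinite real rank. Finally, we show that
$\C$, $\calO_2$ and $\calO_\infty$ are the only separable unital \Cs-algebras
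whose unital embeddings are always approximately unitarily equivalent.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this article is the topology hidden in universal free products of
\Cs-algebras. Pagliero \cite{Pag26} recently answered
\cite[Problem~LXIII]{STW25} by showing that the two copies of the Jiang--Su
algebra $\calZ$ in $\calZ\ast_{\C}\calZ$ are not approximately unitarily
equivalent. His proof maps the free product to an ultraproduct of algebras of
matrix-valued functions, where a theorem of Borsuk--Ulam type applies. The
theorem of Gerstenhaber and Rothaus on equations over groups \cite{GR62} works in
the same way, with the mapping degree on $\U(M_N)$. Both arguments need the
coefficients to be approximable by matrices, and neither applies to an algebra
without traces.

Our main result is that Brouwer's fixed point theorem needs no such
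approximation. For a unital \Cs-algebra $D$, let
$D\langle y\rangle=D\langle y_i: i\in I\rangle$ be the universal unital
\Cs-algebra generated by a unital copy of $D$ and contractions $y_i$. Its
elements are the continuous noncommutative functions of the $y_i$ with
coefficients in $D$.

\begin{introtheorem}\label{thm:A}
Let $D$ be a unital \Cs-algebra and let $(f_i)_{i\in I}$ be contractions in
$D\langle y_i:i\in I\rangle$. Then there are a unital \Cs-algebra $E\supseteq D$
and contractions $x_i\in E$ such that
\[
  x_i=f_i(x)\qquad\text{for all }i\in I.
\]
\end{introtheorem}

For $D=M_N$ and finite $I$, Brouwer's theorem gives this with $E=D$. Already for
$D=C([0,1])$ one has to enlarge $D$, since fixed points need not depend
continuously on a parameter. In general, the unit ball of $B(\calH)$ is not
compact in the strong topology, while multiplication is not jointly continuous in
the weak topology, so the usual infinite-dimensional fixed point theorems do not
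apply to it.

Algebraic topology has been carried into infinite \Cs-algebras before. The closest
precedents known to us are the non-trivial fields of Hilbert spaces of Dixmier and
Douady \cite{DD63}, R{\o}rdam's use \cite{Ror03} of Villadsen's Euler class
obstruction \cite{Vil98}, and the recent failure of $K_1$-injectivity for properly
infinite algebras \cite{PI26}. An Euler class forces a section to vanish at one
point. Theorem~\ref{thm:A} gives an identity between operators on a whole Hilbert
space, and can therefore be used to impose relations.

\begin{introtheorem}\label{thm:B}
Let $d_0,\dots,d_m$ be unitaries in a unital \Cs-algebra $D$, and let
$k_1,\dots,k_m$ be integers with sum $\pm1$. Then there are a unital \Cs-algebra
$E\supseteq D$ and a unitary $u\in E$ such that
\[
  d_0u^{k_1}d_1u^{k_2}\cdots u^{k_m}d_m=1 .
\]
In particular, if $G$ is any group and $w\in G\ast\langle t\rangle$ has exponent
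sum $\pm1$ in $t$, then $G$ embeds into
$(G\ast\langle t\rangle)/\langle\!\langle w\rangle\!\rangle$.
\end{introtheorem}

The last assertion is the injective form of Kervaire's conjecture. It is classical
for finite groups \cite{GR62}, hyperlinear groups \cite{Pes08} and torsion-free
groups \cite{Kly93}. The general case for groups may have been announced elsewhere
this year, and we claim no priority for it.

Next we return to the setting of \cite{Pag26}. We write $\iota_0,\iota_1$ for the
canonical embeddings of $A$ into $A\ast_\C A$, and $\U_0$ for the identity
component of the unitary group.

\begin{introtheorem}\label{thm:C}
Let $A$ and $B$ be unital \Cs-algebras.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For every self-adjoint $h\in A$ and every $w\in\U_0(A\ast_\C A)$,
\[
  \|w\iota_0(h)w^*-\iota_1(h)\|=\max\spec(h)-\min\spec(h).
\]
Hence $\iota_0$ and $\iota_1$ are strongly asymptotically unitarily equivalent
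only if $A\cong\C$.
\item If $A$ is properly infinite and $B\not\cong\C$, then $A\ast_\C B$ has
infinite real rank.
\end{enumerate}
\end{introtheorem}

By \cite[Theorem~3.5]{Pag26}, the formula in (i) holds for all unitaries $w$ if $A$
embeds unitally into an ultraproduct of matrix algebras of prime power sizes. For
general $A$ the restriction to $\U_0$ is necessary, as $A=\calO_\infty$ shows. This
gives a short proof of the main theorem of \cite{PI26}, which answered a question
of Blanchard, Rohde and R{\o}rdam \cite{BRR08}; see Corollary~\ref{cor:K1}.
Part (ii) should be compared with the fact that stable \Cs-algebras have real rank
at most one \cite{BE91}.

In the last part of the article, we settle the uniqueness problem of \cite{Pag26}
for every separable domain. Gabe showed that unital embeddings of $\calO_2$ and of
$\calO_\infty$ are unique in any unital target \cite{Gab20,Gab24}. We show that
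this property characterises the two algebras. Simplicity, nuclearity and the UCT
are not assumed.

\begin{introtheorem}\label{thm:D}
For a separable unital \Cs-algebra $D$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The embeddings $\iota_0,\iota_1\colon D\to D\ast_\C D$ are approximately
unitarily equivalent.
\item Any two unital $\ast$-homomorphisms from $D$ to a unital \Cs-algebra are
asymptotically unitarily equivalent.
\item $D$ is isomorphic to $\C$, $\calO_2$ or $\calO_\infty$.
\end{enumerate}
\end{introtheorem}

The proof of Theorem~\ref{thm:D} rests on classification theory and on
\cite{Pag26}. The proof of Theorem~\ref{thm:A} uses only the GNS construction and
the classical Brouwer theorem. We take as unknowns the vectors $w(x)\xi$, for a
unit vector $\xi$ and finitely many words $w$, and we let the representation of $D$
vary with them. These data are recorded by a positive functional on a matrix
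algebra over $D$, and such functionals form a compact convex set. Once the
functional is frozen, the equations for the vectors are linear. Freezing
coefficients in the presence of an a priori bound is the method of Leray and
Schauder \cite{LS34}, and our use of partitions of unity follows Browder
\cite{Bro68}.

The method has two limits that we have not overcome. It does not reach exponent sums
other than $\pm1$ in Theorem~\ref{thm:B}, and it does not provide an algebra $E$
that is nuclear, or has a trace, when $D$ does.

\subsection*{Statement on the use of AI}
This article, including its proofs, was written by an AI system.

\section{Preliminaries}

Unital \Cs-algebras are nonzero. Their representations, and inclusions written
$E\supseteq D$, are unital. Inner products are linear in the first variable.

\subsection{Noncommutative functions}
A representation of $D\langle y\rangle$ is the same as a representation of $D$
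together with a family of contractions on the same Hilbert space. If $E\supseteq D$
and $x=(x_i)_{i\in I}$ is a family of contractions in $E$, we write $f\mapsto f(x)$
for the $\ast$-homomorphism $D\langle y\rangle\to E$ that fixes $D$ and sends $y_i$
to $x_i$. A \emph{polynomial} is an element of the dense $\ast$-subalgebra generated
by $D$ and the $y_i$.

\subsection{Types of tuples of vectors}
Let $V$ be a finite set, and let $e_{vw}$ be the matrix units of $M_V(\C)$.

\begin{definition}
Let $\pi$ be a representation of $D$ on $\calH$ and let
$\eta=(\eta_v)_{v\in V}\in\calH^V$. The \emph{type} of $(\pi,\eta)$ is the positive
functional $\mu$ on $M_V(D)$ given by
\[
  \mu(d\otimes e_{vw})=\langle\pi(d)\eta_w,\eta_v\rangle .
\]
\end{definition}

Every representation of $M_V(D)$ is the amplification of a representation of $D$.
So, by the GNS construction, every positive functional on $M_V(D)$ is a type. If $M$
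is a finite matrix over $D$ with columns indexed by $V$, then
\begin{equation}\label{eq:type-norm}
  \|\pi(M)\eta\|^2=\mu(M^*M).
\end{equation}
We give functionals the weak$^*$ topology. The pairing $(\mu,m)\mapsto\mu(m)$ is
jointly continuous when $\mu$ ranges over a bounded set and $M_V(D)$ carries the
norm topology.

\subsection{Results from classification theory}
Two unital $\ast$-homomorphisms $\varphi,\psi\colon A\to B$ are
\emph{asymptotically unitarily equivalent} if $u_t\varphi(a)u_t^*\to\psi(a)$ for all
$a\in A$, for some continuous path of unitaries $(u_t)_{t\geq0}$ in $B$. They are
\emph{strongly} so if one can take $u_0=1$. A $\ast$-homomorphism is \emph{full} if
the image of each nonzero element generates the target as an ideal.

The next two theorems are not used in the proofs of
Theorems~\ref{thm:A}--\ref{thm:C}.

\begin{theorem}[{see \cite[Theorems A and B]{Gab24}}]\label{thm:Gabe}
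Let $A$ be separable and nuclear, and let $B$ be unital and properly infinite.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Every $x\in KK(A,B)$ is the class of a full $\ast$-homomorphism $A\to B$. It
can be chosen unital if $A$ is unital and $x_*[1_A]=[1_B]$.
\item If $A$ is a unital Kirchberg algebra, then two full $\ast$-homomorphisms
$A\to B$ with the same $KK$-class are asymptotically Murray--von Neumann equivalent.
If they are unital, they are asymptotically unitarily equivalent.
\end{enumerate}
\end{theorem}

In (ii), the strong $\calO_\infty$-stability of the maps required in \cite{Gab24} is
automatic, because $A\cong A\otimes\calO_\infty$.

\begin{theorem}[{\cite[Theorem 1.1]{Dad03}}]\label{thm:Dadarlat}
A separable nuclear \Cs-algebra satisfies the UCT if each of its finite subsets is
approximately contained, to any given tolerance, in a \Cs-subalgebra that satisfies
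the UCT.
\end{theorem}

For separable $A$ and arbitrary $B$, we let $KK(A,B)$ be the inductive limit of the
groups $KK(A,B_0)$ over the separable subalgebras $B_0\subseteq B$. This is the usual
group when $B$ is $\sigma$-unital, and it is half-exact in $B$ when $A$ is nuclear;
see \cite[Appendix~B]{CGSTW23}. We write $B_\omega$ for the norm ultrapower along a
free ultrafilter on $\mathbb N$, and $\K$ for the compact operators.

\section{The fixed point theorem}

We first prove a fixed point theorem for tuples of vectors.

\begin{notation}\label{not:T}
Let $D$ be a unital \Cs-algebra with a state $\varphi$, and let $R>0$. Let
$V=\{o\}\sqcup V'$ be a finite set with $V'\neq\emptyset$. We write tuples as
$\eta=(\eta_o,\eta')$. For a positive functional $\mu$ on $M_V(D)$, put
\[
  N(\mu)=\sum_{v\in V'}\mu(1\otimes e_{vv}),
\]
so that $N(\mu)=\|\eta'\|^2$ if $(\pi,\eta)$ has type $\mu$. Let
\[
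  \calT=\{\mu\in M_V(D)^*_+\mid
  \mu(d\otimes e_{oo})=\varphi(d)\text{ for all }d\in D,\ N(\mu)\leq R^2\}.
\]
This is a nonempty compact convex set, and $N$ is affine and continuous on it.
\end{notation}

\begin{definition}
A \emph{field} is a rule $g$ that assigns to each pair $(\pi,\eta)$ of type
$\mu\in\calT$ the vector
\[
  g(\eta)=\sum_{v\in V}\pi(m_v(\mu))\eta_v,
\]
where the $m_v\colon\calT\to D$ are fixed norm-continuous maps.
\end{definition}

\begin{proposition}\label{prop:vector}
Let $(g_v)_{v\in V'}$ be fields and let $0<R_0<R$. Suppose that $\|\eta'\|\leq R_0$
whenever $(\pi,\eta)$ has type in $\calT$ and there is $t\in[0,1]$ with
$\eta_v=t\,g_v(\eta)$ for all $v\in V'$. Then there is a pair $(\pi,\eta)$ with type
in $\calT$ such that
\[
  \eta_v=g_v(\eta)\qquad\text{for all }v\in V'.
\]
\end{proposition}

\begin{proof}
There are continuous maps $a\colon\calT\to M_{V'}(D)$ and
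$b\colon\calT\to M_{V',1}(D)$ such that
\[
  (g_v(\eta))_{v\in V'}=\pi(a(\mu))\eta'+\pi(b(\mu))\eta_o
\]
whenever $(\pi,\eta)$ has type $\mu$. Choose a continuous function
$\chi\colon[0,R^2]\to[0,1]$ with $\chi=1$ on $[0,R_0^2]$ and $\chi(R^2)=0$, and set
\[
  L(\mu)=1-\chi(N(\mu))\,a(\mu),\qquad c(\mu)=\chi(N(\mu))\,b(\mu).
\]
For $\mu,\nu\in\calT$, define
\[
  \Delta(\mu,\nu)=\|\pi(L(\mu))\eta'-\pi(c(\mu))\eta_o\|^2,
  \qquad\text{where $(\pi,\eta)$ has type $\nu$.}
\]
By \eqref{eq:type-norm}, $\Delta$ is well defined, jointly continuous, and affine in
$\nu$.

Suppose that $\Delta(\mu,\mu)=0$, and let $(\pi,\eta)$ have type $\mu$. Then
$\eta_v=t\,g_v(\eta)$ for all $v\in V'$, with $t=\chi(N(\mu))$. The hypothesis gives
$N(\mu)\leq R_0^2$, so $t=1$ and we are done. By compactness, it therefore suffices
to derive a contradiction from the assumption that, for some $\varepsilon>0$,
\begin{equation}\label{eq:no-solution}
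  \Delta(\mu,\mu)\geq\varepsilon\qquad\text{for all }\mu\in\calT.
\end{equation}

When $L(\mu)$ is invertible, put $z(\mu)=L(\mu)^{-1}c(\mu)\in M_{V',1}(D)$. The set
\[
  U=\{\mu\in\calT\mid L(\mu)\text{ is invertible and }
  \varphi(z(\mu)^*z(\mu))<R^2\}
\]
is open in $\calT$. If $N(\mu)=R^2$, then $L(\mu)=1$ and $c(\mu)=0$. Thus
\begin{equation}\label{eq:sphere}
  N(\mu)=R^2\quad\Longrightarrow\quad\mu\in U.
\end{equation}
Let $(\pi_\varphi,\xi_\varphi)$ be the GNS representation of $\varphi$ with its cyclic
vector. We now choose a point $\mu^\sharp\in\calT$ for each $\mu\in\calT$.

\emph{Case 1: $\mu\in U$.} Let $\mu^\sharp$ be the type of
$(\xi_\varphi,\pi_\varphi(z(\mu))\xi_\varphi)$. Then
\[
  N(\mu^\sharp)=\varphi(z(\mu)^*z(\mu))<R^2
  \qquad\text{and}\qquad \Delta(\mu,\mu^\sharp)=0.
\]

\emph{Case 2: $\mu\notin\overline U$.} Let $\mu^\sharp$ be the type of
$(\xi_\varphi,(R\xi_\varphi,0,\dots,0))$. Then $N(\mu^\sharp)=R^2$.

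\emph{Case 3: $\mu\in\overline U\setminus U$.} We claim that $\mu^\sharp$ can be
chosen with both $\Delta(\mu,\mu^\sharp)=0$ and $N(\mu^\sharp)=R^2$. Take a net
$\mu_\lambda\to\mu$ in $U$. After passing to a subnet, $\mu_\lambda^\sharp$ converges
to some $\nu\in\calT$, and $\Delta(\mu,\nu)=0$ by continuity. If $L(\mu)$ is
invertible, then
\[
  N(\nu)=\lim_\lambda\varphi(z(\mu_\lambda)^*z(\mu_\lambda))
  =\varphi(z(\mu)^*z(\mu))\geq R^2,
\]
because $\mu\notin U$. In this case take $\mu^\sharp=\nu$.

Suppose instead that $L(\mu)$ is not invertible. Then $L(\mu)^*L(\mu)$ is not
invertible either. Indeed, otherwise the invertible elements $L(\mu_\lambda)$ would
eventually be uniformly bounded below, their inverses would be uniformly bounded, and
their limit would be invertible. Hence there is a state $\psi$ on $M_{V'}(D)$ with
$\psi(L(\mu)^*L(\mu))=0$. Composing with the compression to this corner, regard $\psi$
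as a functional on $M_V(D)$. It is the type of a tuple $(0,\zeta)$, where $\zeta$ is a
unit vector annihilated by $L(\mu)$. Therefore
\[
  \mu^\sharp=\nu+(R^2-N(\nu))\psi
\]
belongs to $\calT$ and has the two required properties. This proves the claim.

Each $\mu\in\calT$ has an open neighbourhood $O_\mu$ such that, for all $\nu\in O_\mu$,
\begin{equation}\label{eq:local}
  \nu\in U\ \Longrightarrow\ \Delta(\nu,\mu^\sharp)<\varepsilon,
  \qquad\qquad
  \nu\notin U\ \Longrightarrow\ N(\mu^\sharp)=R^2.
\end{equation}
Indeed, in Case 3 take $\{\nu\mid\Delta(\nu,\mu^\sharp)<\varepsilon\}$, in Case 1 take
the intersection of this set with $U$, and in Case 2 take
$\calT\setminus\overline U$.

Choose a finite subcover $O_{\mu_1},\dots,O_{\mu_l}$ of $\calT$ and a subordinate
partition of unity $\theta_1,\dots,\theta_l$. The map
\[
  \nu\longmapsto\sum_{j=1}^l\theta_j(\nu)\,\mu_j^\sharp
\]
is a continuous self-map of the convex hull of $\mu_1^\sharp,\dots,\mu_l^\sharp$. By
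Brouwer's theorem, it has a fixed point $\nu$. If $\nu\notin U$, then
\eqref{eq:local} gives $N(\nu)=R^2$, contrary to \eqref{eq:sphere}. If $\nu\in U$,
then \eqref{eq:local} gives
\[
  \Delta(\nu,\nu)=\sum_{j=1}^l\theta_j(\nu)\,\Delta(\nu,\mu_j^\sharp)<\varepsilon,
\]
contrary to \eqref{eq:no-solution}.
\end{proof}

The representation must be allowed to vary. For the unilateral shift $s$, Kakutani's
map $\zeta\mapsto s\zeta+(1-\|\zeta\|^2)^{1/2}\delta_0$ has no fixed point in the unit
ball of $\ell^2$ \cite{Kak43}. It acquires one when we add a representation of the
Toeplitz algebra in which $s$ fixes a unit vector.

The next lemma recovers operators from vectors in a continuous way. For a tuple
$\eta\in\calH^V$, let $T_\eta\colon\C^V\to\calH$ be the operator sending the basis
vector $e_v$ to $\eta_v$. Thus $T_\eta^*T_\eta$ is the Gram matrix of $\eta$.

\begin{lemma}\label{lem:interpolation}
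Let $W\subseteq V$ be nonempty finite sets, let $\alpha,\beta\colon W\to V$ be maps,
and let $\varepsilon>0$. There is a continuous map $c\colon M_V(\C)_+\to M_V(\C)$ such
that, for every tuple $\eta\in\calH^V$, the operator
\[
  X_\eta=T_\eta\,c(T_\eta^*T_\eta)\,T_\eta^*
\]
has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\|X_\eta\|\leq1$.
\item If some contraction $X$ on $\calH$ satisfies $X\eta_w=\eta_{\alpha(w)}$ and
$X^*\eta_w=\eta_{\beta(w)}$ for all $w\in W$, then
\[
  \|X_\eta\eta_w-\eta_{\alpha(w)}\|<\varepsilon
  \quad\text{and}\quad
  \|X_\eta^*\eta_w-\eta_{\beta(w)}\|<\varepsilon
  \qquad\text{for all }w\in W.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Gamma=T_\eta^*T_\eta$, and let $T_\eta=J\Gamma^{1/2}$ be the polar
decomposition. For $c\in M_V(\C)$, the norm of $T_\eta cT_\eta^*$ is
\[
  P(\Gamma,c)=\|\Gamma^{1/2}c\,\Gamma^{1/2}\|,
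\]
and the largest of the errors in (ii) for this operator is
\[
  Q(\Gamma,c)=\max_{w\in W}\max\bigl\{
  \|\Gamma^{1/2}(c\,\Gamma e_w-e_{\alpha(w)})\|,\
  \|\Gamma^{1/2}(c^*\Gamma e_w-e_{\beta(w)})\|\bigr\}.
\]
Both functions are continuous, and convex in $c$.

Let $S$ be the set of those $\Gamma\geq0$ for which there is a contraction
$Y\in M_V(\C)$ with
\[
  Y\Gamma^{1/2}e_w=\Gamma^{1/2}e_{\alpha(w)},\qquad
  Y^*\Gamma^{1/2}e_w=\Gamma^{1/2}e_{\beta(w)}\qquad(w\in W).
\]
It is closed, since the unit ball of $M_V(\C)$ is compact. If $X$ is as in (ii), then
$Y=J^*XJ$ shows that $\Gamma\in S$.

For $\Gamma\in S$, choose such a $Y$ and put
$c_\Gamma=\lambda\Gamma^{-1/2}Y\Gamma^{-1/2}$, where $0<\lambda<1$ and the inverse is
taken on the support of $\Gamma$. Then $P(\Gamma,c_\Gamma)\leq\lambda$ and
$Q(\Gamma,c_\Gamma)\leq(1-\lambda)\|\Gamma\|^{1/2}$. If $\lambda$ is close enough to
$1$, we have $P(\,\cdot\,,c_\Gamma)<1$ and $Q(\,\cdot\,,c_\Gamma)<\varepsilon$ on an
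open neighbourhood of $\Gamma$. These neighbourhoods and the complement of $S$ cover
$M_V(\C)_+$. Use a subordinate locally finite partition of unity to average the
matrices $c_\Gamma$, with the matrix $0$ assigned to the complement of $S$. By
convexity, the resulting map $c$ satisfies $P(\Gamma,c(\Gamma))\leq1$ for all $\Gamma$,
and $Q(\Gamma,c(\Gamma))<\varepsilon$ for $\Gamma\in S$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix a state $\varphi$ on $D$. Let $F$ be a nonempty finite subset of the unit ball of
$D$, let $I_0\subseteq I$ be finite, let $k\geq1$, and put $\varepsilon=k^{-2}$. For
$i\in I_0$, choose a polynomial $p_i$ with $\|p_i\|\leq1$ and
$\|p_i-f_i\|<\varepsilon$.

Consider formal words in the alphabet $F\sqcup\{y_i,y_i^*\mid i\in I_0\}$. Let $W$ be
the set of words of length at most $k$, let $V$ be the set of words of length at most
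$k+1$, and let $o$ be the empty word. A word also denotes the corresponding
contraction in $D\langle y\rangle$. We use Notation~\ref{not:T} with
$R_0=|V'|^{1/2}$ and $R=R_0+1$.

For each $i\in I_0$, apply Lemma~\ref{lem:interpolation} with $\alpha(w)=y_iw$ and
$\beta(w)=y_i^*w$. This gives a map $c_i$, and a contraction $X_{i,\eta}$ for every
tuple $\eta$. Given $(\pi,\eta)$, let $\rho_\eta$ be the representation of
$D\langle y\rangle$ that extends $\pi$ and satisfies
\[
  \rho_\eta(y_i)=X_{i,\eta}\quad(i\in I_0),
  \qquad\rho_\eta(y_i)=0\quad(i\notin I_0).
\]
Every element of $V'$ is uniquely a letter followed by a word $w\in W$. So we may
define $(g_v)_{v\in V'}$ by
\begin{equation}\label{eq:fields}
  g_{dw}(\eta)=\pi(d)\eta_w,\qquad
  g_{y_iw}(\eta)=\rho_\eta(p_i)\eta_w,\qquad
  g_{y_i^*w}(\eta)=\rho_\eta(p_i)^*\eta_w,
\end{equation}
for $d\in F$, $i\in I_0$ and $w\in W$.

We check that these are fields. The fields form a linear space that contains
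$\eta\mapsto\eta_w$ and is stable under applying $\pi(d)$, for any $d\in D$. If
$g(\eta)=\sum_v\pi(m_v(\mu))\eta_v$ is a field, then
\[
  X_{i,\eta}\,g(\eta)
  =\sum_{u,u',v\in V}c_i(\Gamma_\mu)_{uu'}\;
  \mu\bigl(m_v(\mu)\otimes e_{u'v}\bigr)\;\eta_u ,
\]
where $\Gamma_\mu=(\mu(1\otimes e_{uv}))_{u,v}$ is the Gram matrix of $\eta$. The
scalar coefficients on the right are continuous in $\mu$, so this is again a field.
The same holds for $X_{i,\eta}^*$. Since the $p_i$ are polynomials, each $g_v$ is a
field.

Suppose that $(\pi,\eta)$ has type in $\calT$ and that $\eta_v=t\,g_v(\eta)$ for all
$v\in V'$, where $t\in[0,1]$. We have $\|\eta_o\|=1$, and the operators in
\eqref{eq:fields} are contractions. By induction on the length of $v$, it follows that
$\|\eta_v\|\leq1$ for all $v\in V$. Hence $\|\eta'\|\leq R_0$.

Proposition~\ref{prop:vector} now yields a pair $(\pi,\eta)$ with type in $\calT$ such
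that $\eta_v=g_v(\eta)$ for all $v\in V'$. Write $\rho=\rho_\eta$ and $\xi=\eta_o$. By
\eqref{eq:fields}, the contraction $X=\rho(p_i)$ satisfies the hypothesis of
Lemma~\ref{lem:interpolation}(ii). Therefore
\begin{equation}\label{eq:approx}
  \|\rho(y_i)\eta_w-\eta_{y_iw}\|<\varepsilon,\qquad
  \|\rho(y_i^*)\eta_w-\eta_{y_i^*w}\|<\varepsilon
  \qquad(i\in I_0,\ w\in W).
\end{equation}
We also have $\rho(d)\eta_w=\eta_{dw}$ for $d\in F$. Induction on the length gives
$\|\rho(w)\xi-\eta_w\|\leq k\varepsilon$ for $w\in W$. Since
$\eta_{y_iw}=\rho(p_i)\eta_w$, the first inequality in \eqref{eq:approx} says that
$\|\rho(y_i-p_i)\eta_w\|<\varepsilon$. Thus, for $i\in I_0$ and $w\in W$,
\begin{align*}
  \|\rho((y_i-f_i)w)\xi\|
  &\leq\|p_i-f_i\|+2\|\rho(w)\xi-\eta_w\|+\|\rho(y_i-p_i)\eta_w\|\\
  &\leq(2k+2)\varepsilon\leq 4/k .
\end{align*}

The states $\langle\rho(\,\cdot\,)\xi,\xi\rangle$ on $D\langle y\rangle$ extend
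$\varphi$, and they form a net indexed by the triples $(F,I_0,k)$. Let $\psi$ be a
cluster point. Then $\psi|_D=\varphi$, and
\[
  \psi\bigl(w^*(y_i-f_i)^*(y_i-f_i)w\bigr)=0
\]
for every $i\in I$ and every word $w$ in the $y_j$, the $y_j^*$ and contractions of
$D$. These words span a dense subspace of $D\langle y\rangle$. Hence the GNS
representation of $\psi$ annihilates $y_i-f_i$ for all $i\in I$.

Finally, let $\sigma$ be the direct sum of these GNS representations over all states
$\varphi$ of $D$. It is faithful on $D$, so $E=\sigma(D\langle y\rangle)$ and
$x_i=\sigma(y_i)$ are as required.
\end{proof}

\section{Equations and obstructions in free products}

Theorems~\ref{thm:B} and \ref{thm:C}(i) both come from the following unitary version
of Theorem~\ref{thm:A}. Let $z$ be the canonical unitary generator of $C(\mathbb T)$.
For $g\in D\ast_\C C(\mathbb T)$ and a unitary $u\in E\supseteq D$, write $g(u)$ for the
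image of $g$ under the $\ast$-homomorphism that fixes $D$ and sends $z$ to $u$.

\begin{lemma}\label{lem:unitary}
For every $g\in\U_0(D\ast_\C C(\mathbb T))$ there are a unital \Cs-algebra
$E\supseteq D$ and a unitary $u\in E$ with $u=g(u)$.
\end{lemma}

\begin{proof}
Consider the surjection $D\langle y\rangle\to D\ast_\C C(\mathbb T)$, in one variable,
that sends $y$ to $z$. Being a product of exponentials, $g$ lifts to a unitary
$f\in D\langle y\rangle$. Theorem~\ref{thm:A} gives a contraction $u\in E\supseteq D$
with $u=f(u)$. Since $f$ is unitary, so is $u$. Hence evaluation at $u$ factors through
$D\ast_\C C(\mathbb T)$, and $f(u)=g(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may enlarge $D$ to $B(\calH)$, whose unitary group is connected. After taking
inverses if necessary, the $k_j$ have sum $1$. The unitary
$w=d_0z^{k_1}d_1\cdots z^{k_m}d_m$ is then homotopic to $z$, so
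$g=w^*z\in\U_0(D\ast_\C C(\mathbb T))$. A unitary $u$ with $u=g(u)$ satisfies $w(u)=1$.

For a group $G$, apply this to $D=\Cs_r(G)$. We obtain a homomorphism
$G\ast\langle t\rangle\to\U(E)$ that is injective on $G$ and sends $w$ to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(i)}]
Put $\delta=\max\spec(h)-\min\spec(h)$. After subtracting a scalar we have
$\|h\|=\delta/2$, so the norm in question is at most $\delta$.

Let $A\subseteq D=B(\calH)$ be the universal representation. There, $\max\spec(h)$ and
$\min\spec(h)$ are eigenvalues of $h$. Let $v\in D$ be a unitary that carries a unit
eigenvector for the first to one for the second. Then $\|v^*hv-h\|\geq\delta$. Define
\[
  q\colon A\ast_\C A\to D\ast_\C C(\mathbb T),\qquad
  q(\iota_0(a))=a,\quad q(\iota_1(a))=zaz^* .
\]
The unitary $g=q(w)v$ is homotopic to $1$, so Lemma~\ref{lem:unitary} gives a unitary
$u\in E\supseteq D$ with $u=g(u)$. Composing $q$ with evaluation at $u$, we get a
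$\ast$-homomorphism that sends $w$ to $uv^*$, $\iota_0(h)$ to $h$, and $\iota_1(h)$ to
$uhu^*$. Hence
\[
  \|w\iota_0(h)w^*-\iota_1(h)\|\geq\|uv^*hvu^*-uhu^*\|\geq\delta .
\]
The last assertion follows because a path of unitaries that starts at $1$ stays in
$\U_0(A\ast_\C A)$.
\end{proof}

As an illustration, we recover the main result of \cite{PI26}.

\begin{corollary}\label{cor:K1}
The properly infinite \Cs-algebra $\calO_\infty\ast_\C\calO_\infty$ is not
$K_1$-injective.
\end{corollary}

\begin{proof}
Its $K_1$-group vanishes by \cite{Ger97}. Let $p\in\calO_\infty$ be a projection other
than $0$ and $1$. By \cite[Proposition~4.4]{Gab20}, there is a unitary $w$ with
$\|w\iota_0(p)w^*-\iota_1(p)\|<1$. By Theorem~\ref{thm:C}(i), $w$ is not homotopic
to $1$.
\end{proof}

We turn to the real rank. By definition \cite{BP91}, a unital \Cs-algebra has real rank
less than $n$ if the self-adjoint $n$-tuples $(k_1,\dots,k_n)$ with $\sum_jk_j^2$
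invertible are dense among all self-adjoint $n$-tuples. So the following statement
implies Theorem~\ref{thm:C}(ii).

\begin{theorem}
Let $A$ and $B$ be unital \Cs-algebras, with $A$ properly infinite and
$B\not\cong\C$. For every $n\geq1$ there are self-adjoint elements
$h_1,\dots,h_n\in A\ast_\C B$ such that any self-adjoint elements $k_1,\dots,k_n$ with
$\|k_j-h_j\|\leq1$ lie in a common proper closed two-sided ideal.
\end{theorem}

\begin{proof}
Choose isometries $s_0,\dots,s_{n+1}\in A$ with orthogonal ranges, and a positive
contraction $b\in B$ with $0,1\in\spec(b)$. Let $\kappa$ be an infinite cardinal that
is at least the dimension of the universal representations of $A$ and $B$. Their
$\kappa$-fold multiples represent $A$ and $B$ on one Hilbert space $\calH$ of dimension
$\kappa$, and the eigenspaces of $b$ for $0$ and $1$ have dimension $\kappa$. Choose a
closed subspace of dimension $\kappa$ in each of these eigenspaces, so that their sum
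has codimension $\kappa$. Conjugating the representation of $B$ by a unitary, we can
move these subspaces onto $s_1\calH\oplus\dots\oplus s_n\calH$ and $s_0\calH$,
respectively. With $e=\sum_{j=0}^ns_js_j^*$, we then have
\[
  be=eb=s_0s_0^*.
\]

Let $D=B(\calH)$. In $D\langle y_1,\dots,y_n\rangle$, put
\[
  a_j=\tfrac12(y_j+y_j^*),\qquad r=s_0+\sum_{j=1}^ns_ja_j,\qquad p=r(r^*r)^{-1}r^*.
\]
Here $r^*r=1+\sum_ja_j^2$ is invertible, and $p$ is a projection. Scaling the $a_j$ to
zero connects $p$ to $s_0s_0^*$ through subprojections of $e$. So there is a unitary
$u$ that commutes with $e$ and satisfies $us_0s_0^*u^*=p$.

Let $q\colon A\ast_\C B\to D\langle y_1,\dots,y_n\rangle$ be the inclusion on $A$, and
the inclusion followed by $\operatorname{Ad}(u)$ on $B$. Then $eq(b)e=p$, so the image
of $q$ contains
\[
  s_0^*ps_0=(r^*r)^{-1}\qquad\text{and}\qquad
  s_j^*ps_0=a_j(r^*r)^{-1}\quad(1\leq j\leq n).
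\]
It therefore contains each $a_j$. Choose self-adjoint elements $h_j$ with
$q(h_j)=a_j$.

Given $k_1,\dots,k_n$ as in the statement, apply Theorem~\ref{thm:A} to the
self-adjoint contractions $f_j=a_j-q(k_j)$. We get contractions $x_j=f_j(x)$ in some
$E\supseteq D$. They are self-adjoint, so $a_j(x)=x_j$, and hence $q(k_j)(x)=0$. Thus
all the $k_j$ lie in the kernel of a unital $\ast$-homomorphism $A\ast_\C B\to E$.
\end{proof}

\section{\Cs-algebras with unique embeddings}

In this section we prove Theorem~\ref{thm:D}. We regard $KK$ as a triangulated
category \cite{MN06}. The following lemma supplies the UCT.

\begin{lemma}\label{lem:UCT}
Let $P$ be a unital Kirchberg algebra, let $Q$ be separable and nuclear, and let
\[
  \C\longrightarrow P\overset{q}{\longrightarrow}Q\longrightarrow\Sigma\C
\]
be an exact triangle in $KK$. If the image of $q$ in $KK(P,Q_\omega)$ is zero, then $P$
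satisfies the UCT.
\end{lemma}

\begin{proof}
Since $Q$ is nuclear, the last morphism is the boundary class of an extension
\[
  0\longrightarrow\K\longrightarrow E\overset{\pi}{\longrightarrow}Q\longrightarrow0,
\]
with $E$ separable and nuclear. Comparing the two triangles, we obtain a
$KK$-equivalence $x\in KK(P,E)$ with $\pi_*(x)=q$. By Theorem~\ref{thm:Gabe}(i), its
inverse is the class of an injective $\ast$-homomorphism $\beta\colon E\to P$. Put
\[
  B=P\otimes\calO_\infty,\qquad C=(\beta(\K)+\C1_P)\otimes\calO_\infty\subseteq B.
\]
Every ideal of $C$ satisfies the UCT, and hence so does every corner of $C$.

The sequence $0\to\K_\omega\to E_\omega\to Q_\omega\to0$ is exact. By hypothesis and
half-exactness, the image of $x$ in $KK(P,E_\omega)$ comes from $KK(P,\K_\omega)$.
Applying $\beta_\omega$, we see that the class of
\[
  \gamma\colon P\to B_\omega,\qquad\gamma(a)=a\otimes1,
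\]
comes from $KK(P,C_\omega)$. By Theorem~\ref{thm:Gabe}(i), there is a nonzero
$\ast$-homomorphism $\theta\colon P\to C_\omega$ that has the same class as $\gamma$ in
$KK(P,B_\omega)$. Since $P$ and $B_\omega$ are simple, both maps are full in
$B_\omega$. Theorem~\ref{thm:Gabe}(ii) and the usual reindexing argument give
$v\in B_\omega$ with
\[
  v^*v=1,\qquad vv^*=\theta(1),\qquad v^*\theta(a)v=\gamma(a)\quad(a\in P).
\]
Lift $\theta(1)$ to projections $p_n\in C$. Lift $v$ to elements $v_n\in B$ with
$v_n^*v_n=1$ and $v_nv_n^*=p_n$ for all $n$ in a set belonging to $\omega$. Then every
finite subset of $P\otimes1$ is approximately contained in some subalgebra
$v_n^*Cv_n\cong p_nCp_n$.

The first factor embedding $P\to B$ is approximately unitarily equivalent to an
isomorphism \cite[Section~7.2]{Ror02}. So every finite subset of $B$ is approximately
contained in a unitary conjugate of such a subalgebra. By Theorem~\ref{thm:Dadarlat},
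$P\cong B$ satisfies the UCT.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Clearly (ii) implies (i). If $D$ is $\calO_2$ or $\calO_\infty$, then any two unital
$\ast$-homomorphisms from $D$ to the same algebra are full and have the same
$KK$-class. So (iii) implies (ii), by Theorem~\ref{thm:Gabe}(ii).

Assume (i). By the universal property of the free product,
\begin{equation}\label{eq:unique}
  \parbox{0.8\textwidth}{any two unital $\ast$-homomorphisms from $D$ to a unital
  \Cs-algebra are approximately unitarily equivalent.}
\end{equation}
This applies to the two factor embeddings into $D\otimes_{\min}D$, so $D$ is simple and
nuclear by \cite[Lemma~3.10]{KP00}. Hence $P=D\otimes\calO_\infty$ is a unital
Kirchberg algebra, and the inclusion $D\to P$ is a $KK$-equivalence.

We first show that $P$ is $\calO_2$ or $\calO_\infty$. Complete the unital map
$\C\to D$ to an exact triangle
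\[
  \C\longrightarrow D\overset{q}{\longrightarrow}Q\longrightarrow\Sigma\C
\]
with $Q$ separable and nuclear. By \cite[Proposition~8.4.5]{Ror02}, we may take $Q$ to
be a Kirchberg algebra. After passing to a corner, $Q$ is unital and $[1_Q]=0$. Since
$q_*[1_D]=0$, Theorem~\ref{thm:Gabe}(i) realises both $q$ and $0$ by unital
$\ast$-homomorphisms $D\to Q$. By \eqref{eq:unique}, these become unitarily equivalent
in $Q_\omega$. Lemma~\ref{lem:UCT} shows that $P$, and hence $D$, satisfies the UCT.

It also follows that $q$ induces the zero map on $K$-theory with coefficients in
$\mathbb Z$ and in $\mathbb Z/n$. So the map $\C\to D$ is surjective on all these
groups. Thus $K_0(D)$ is generated by $[1_D]$, while $K_1(D)=0$ and
$K_1(D;\mathbb Z/n)=0$ for all $n\geq2$. The last condition implies that $K_0(D)$ is
torsion-free. Therefore $(K_0(P),[1_P],K_1(P))$ is $(0,0,0)$ or $(\mathbb Z,1,0)$. By
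the Kirchberg--Phillips theorem \cite{Phi00}, $P$ is $\calO_2$ or $\calO_\infty$.

Suppose now that $D$ has a tracial state. By nuclearity and Connes' theorem, each
extreme trace is induced by a unital $\ast$-homomorphism into the hyperfinite
$\mathrm{II}_1$ factor. So the trace is unique, by \eqref{eq:unique}. Moreover,
$[1_D]\neq0$. Hence $D\otimes\calZ$ is a simple, separable, unital, nuclear,
$\calZ$-stable algebra that satisfies the UCT and has the Elliott invariant of $\calZ$.
By the classification theorem \cite{CGSTW23}, $D\otimes\calZ\cong\calZ$. In particular,
$D$ embeds unitally into $M_{2^\infty}$, and thus into $\prod_\omega M_{2^n}$.
Pagliero's theorem \cite[Theorem~3.5]{Pag26} states that (i) fails for every unital
subalgebra of this ultraproduct other than $\C$. So $D\cong\C$.

Suppose finally that $D$ has no tracial state. As $D$ is simple and nuclear, $M_n(D)$
is properly infinite for some $n$, by \cite{BH82,Haa14}. Apply
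Theorem~\ref{thm:Gabe}(i) to $n$ times the inverse of the $KK$-equivalence $D\to P$.
This gives a unital $\ast$-homomorphism $P\to M_n(D)$. By \eqref{eq:unique}, the
composition $D\to P\to M_n(D)$ is approximately unitarily equivalent to
$d\mapsto d\otimes1_n$. Since $P$ is simple and purely infinite, it follows that
\[
  1_D\precsim b\otimes1_n\qquad\text{for every nonzero }b\in D_+,
\]
where $\precsim$ denotes Cuntz subequivalence. The algebra $D$ is simple, unital and
infinite-dimensional. So Glimm's halving lemma provides, for every nonzero $a\in D_+$, a
nonzero $b\in D_+$ with $b\otimes1_n\precsim a$. Hence $1_D\precsim a$, and $D$ is
purely infinite. By Kirchberg's absorption theorem \cite{KP00}, $D\cong P$. Thus $D$ is
$\calO_2$ or $\calO_\infty$.
\end{proof}

\end{document}
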